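\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\sph}{\mathbb{S}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\Sch}{\mathfrak{S}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Ric}{Ric}

\title{Massive Dirac determinants and the round three-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, for every mass $m>0$, the round metric maximizes the determinant of $D^2+m^2$ among conformal metrics of the same volume on $\sph^3$, and that it is the only maximizer up to conformal diffeomorphisms. This follows from a sharp conformally invariant bound for the renormalized determinant of the Euclidean Dirac operator with a variable mass, which may change sign.
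\end{abstract}

\maketitle

{\footnotesize
\emph{Keywords}: Dirac operator, zeta-regularized determinants, extremal metrics, reflection positivity, sharp Sobolev inequalities

\medskip

\emph{2020 MSC}: 58J52, 53C27, 35A23, 81Q10.
}

\section{Introduction}

\subsection{Main results.}
This paper concerns the functional
\begin{equation}\label{eq:functional}
g\longmapsto \det(D_g^2+m^2),\qquad m>0,
\end{equation}
where $g$ is a smooth metric on $\sph^3$ conformal to the round metric $g_0$, $D_g$ is its Dirac operator, and $\det$ is the zeta-regularized determinant.

For $m=0$ the functional is constant on the conformal class. For $m>0$ it is not, and no formula of Polyakov type is available to describe its variation. The problem is to find its global maximum at fixed volume. We solve it for all masses.

\begin{thm}\label{thm:main}
Let $m>0$, and let $g$ be a smooth metric conformal to $g_0$ with $\Vol(g)=\Vol(g_0)=2\pi^2$. Then
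\begin{equation}\label{eq:main}
\det(D_g^2+m^2)\leq\det(D_{g_0}^2+m^2).
\end{equation}
Equality holds if and only if $g=f^*g_0$ for a conformal diffeomorphism $f$ of $\sph^3$.
\end{thm}

Under stereographic projection the conformal factor becomes a variable mass for the Euclidean operator $D=-i\sigma\cdot\nabla$ on $L^2(\R^3,\C^2)$. In this form the inequality holds without any condition on the sign of the mass. Let $E=\dot H^{1/2}(\R^3,\R)\subset L^3(\R^3)$, with norm
\[
\|V\|_*^2=\int_{\R^3}V\sqrt{-\Delta}\,V\,dx .
\]

\begin{defi}
For $V\in E$ put $X_V=(\sgn D)|D|^{-1/2}V|D|^{-1/2}$. The \emph{renormalized determinant} associated with $V$ is
\begin{equation}\label{eq:Z}
\cZ(V)=e^{-\frac18\|V\|_*^2}\prod_j(1+\mu_j^2)e^{-\mu_j^2},
\end{equation}
where the $\mu_j$ are the non-zero eigenvalues of $X_V$, counted with algebraic multiplicity.
\end{defi}

We will see that the product converges and is non-negative. Formally, $\cZ(V)=|\det(D+iV)/\det D|^2$. Set
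\[
V_0(x)=\frac{2}{1+|x|^2},\qquad
\Phi(m)=2\pi\int_0^m\Big(t^2+\frac14\Big)\tanh(\pi t)\,dt .
\]

\begin{thm}\label{thm:flat}
Let $V\in E$, and define $m\geq0$ by $\int_{\R^3}|V|^3dx=2\pi^2m^3$. Then
\begin{equation}\label{eq:flat}
\cZ(V)\leq e^{-\Phi(m)} .
\end{equation}
Equality holds for $V=\pm mV_0$.
\end{thm}

We write $\zeta_g(s)$ for the meromorphic continuation of $\Tr|D_g|^{-2s}$.

\begin{corollary}\label{cor:main}
\leavevmode
\begin{enumerate}
\item[(i)] If $g$ is as in Theorem \ref{thm:main} and $\frac12<s<1$, then $\zeta_g(s)\leq\zeta_{g_0}(s)$, with the same cases of equality.
\item[(ii)] Every $V\in E$ satisfies
\[
\cZ(V)\leq\exp\Big(-\frac1{3\pi}\int_{\R^3}|V|^3dx\Big),
\]
and the constant $\frac1{3\pi}$ is optimal.
\end{enumerate}
\end{corollary}

\begin{remark}
The inequalities \eqref{eq:main} connect two sharp Sobolev inequalities. As $m\to0$, the terms of order $m^2$ give the sharp embedding $\dot H^{1/2}(\R^3)\subset L^3$ of Lieb \cite{Lieb83}. As $m\to\infty$, the terms of order $m$ say that $g_0$ minimizes the total scalar curvature at fixed volume in its conformal class. This is the sharp embedding $\dot H^1(\R^3)\subset L^6$.
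\end{remark}

The proofs rest on the behaviour of $\cZ$ under reflections. For $V\in E$ and $x=(x',x_3)$, let $V^\pm(x)=V(x',\pm|x_3|)$.

\begin{thm}\label{thm:reflection}
Every $V\in E$ satisfies $\cZ(V)^2\leq\cZ(V^+)\,\cZ(V^-)$.
\end{thm}

This is a form of reflection positivity for fermions, in the sense of Osterwalder and Schrader \cite{OS}. Lattice inequalities of this kind appear in Lieb's solution of the flux phase problem \cite{Lieb94}. The idea of applying reflection positivity to all spheres that bisect a conformally invariant mass is due to Frank and Lieb \cite{FL}, who used it for the Hardy--Littlewood--Sobolev functional. Here the functional is not quadratic, not homogeneous, and has to be renormalized.

\subsection{Background and motivations.}
In even dimensions the massless determinant is governed by local variational formulas. They lead to the global extremal properties of the round metric proved by Onofri \cite{On} and Osgood, Phillips and Sarnak \cite{OPS} on $\sph^2$, by Branson, Chang and Yang \cite{BCY} on $\sph^4$, and by Branson \cite{Br} on $\sph^6$.

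In odd dimensions, Richardson \cite{Ri} and Okikiolu \cite{Ok} showed that the round $\sph^3$ is a local maximum for the determinant of the Laplacian. M\o ller \cite{Mo} obtained local results for $\det D^2$ under non-conformal deformations.

The closest global result is that of Morpurgo \cite{Mor}. He proved sharp inequalities for trace functionals, including zeta functions, of scalar conformally covariant operators on $\sph^n$. His method is rearrangement of multiple integrals and path integrals, which requires positive kernels. The Green kernel of $D$ is matrix-valued and odd. Theorem \ref{thm:main} and Corollary \ref{cor:main}(i) are spinorial counterparts of his inequalities in dimension three.

The functional $\cZ$ also occurs in quantum field theory. In the three-dimensional Gross--Neveu model with a marginal cubic coupling, the effective action per flavour in the limit of many flavours is
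\[
-\frac12\log\cZ(V)+\lambda\int_{\R^3}V^3dx .
\]
Its stability is usually read off from constant fields, see for instance \cite{CL}. By Corollary \ref{cor:main}(ii) this action is non-negative on all of $E$ when $|\lambda|\leq\frac1{6\pi}$. For $|\lambda|>\frac1{6\pi}$ it is unbounded below on the multiples of $V_0$.

Our results are confined to dimension three and to the round conformal class. In particular, they do not decide the question of Fischetti, Wallis and Wiseman \cite{FWW} on massive Dirac fermions over $\sph^2$, where the expected inequality goes in the opposite direction.

\subsection{Outline of the paper.}
Section \ref{sec:prelim} collects the properties of $\cZ$ and identifies it with \eqref{eq:functional}. In Section \ref{sec:inequality} we deduce Theorem \ref{thm:flat} from Theorem \ref{thm:reflection}. The extremal metrics are classified in Section \ref{sec:classification}, where we also prove Corollary \ref{cor:main}. Theorem \ref{thm:reflection} is proved in Section \ref{sec:reflection}, which depends only on Section \ref{sec:prelim}.

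\section{Preliminaries}\label{sec:prelim}

\subsection{The Dirac operator of a conformal metric}
Let $\sigma=(\sigma_1,\sigma_2,\sigma_3)$ be the Pauli matrices. The inverse of $D$ is convolution with
\[
G(x)=\frac{i\,\sigma\cdot x}{4\pi|x|^3},
\]
and we denote this operator by $G$ as well.

In a stereographic chart $g_0=V_0^2|dx|^2$. Any smooth conformal metric on $\sph^3$ has the form $g=V^2|dx|^2$, with $V>0$ and $\partial^\alpha V=O(|x|^{-2-|\alpha|})$. In particular $V\in E$ and $\Vol(g)=\int V^3dx$. Under the usual isometric identification of spinor bundles one has $D_g=V^{-2}DV$, see \cite{Gi}. Hence the kernel of $D_g^{-1}$ with respect to $dv_g=V^3dx$ is
\begin{equation}\label{eq:green}
V(x)^{-1}G(x-y)V(y)^{-1},
\end{equation}
and $D_g^{-1}$ is unitarily equivalent to $V^{1/2}GV^{1/2}$ on $L^2(\R^3,\C^2)$.

The eigenvalues of $D_{g_0}$ are $\pm\lambda$ with $\lambda=\frac32,\frac52,\dots$, each of multiplicity $\lambda^2-\frac14$ \cite{Gi}.

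\subsection{The space $E$}
At a point near which a bounded function $V$ is of class $C^2$, one has
\begin{equation}\label{eq:half}
\sqrt{-\Delta}\,V(x)=-\frac1{2\pi^2}\int_{\R^3}\frac{V(x+z)+V(x-z)-2V(x)}{|z|^4}\,dz .
\end{equation}
Thus, for $V,W\in C_c^\infty(\R^3)$ with disjoint supports,
\begin{equation}\label{eq:cross}
\langle V,W\rangle_*=-\frac1{\pi^2}\iint\frac{V(x)W(y)}{|x-y|^4}\,dx\,dy .
\end{equation}

A M\"obius transformation $f$ acts on $E$ by $V_f=|\det df|^{1/3}\,V\circ f$. This action preserves both $\|\cdot\|_*$ and $\|\cdot\|_3$ \cite{Lieb83}. The embedding $E\subset L^p_{\rm loc}$ is compact for $p<3$. We also need two standard facts about sequences.
\begin{enumerate}
\item[(C1)] If $(V_n)$ is bounded in $E$ and $\liminf\|V_n\|_3>0$, then a subsequence has a non-zero weak limit after the action of suitable translations and dilations \cite{Ge}.
\item[(C2)] If $(r_n)$ is bounded in $L^3$ and tends to zero almost everywhere, then $\|V+r_n\|_3^3=\|V\|_3^3+\|r_n\|_3^3+o(1)$ for every $V\in L^3$ \cite{BL}.
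\end{enumerate}

The next lemma is known, see Lopes and Mari\c{s} \cite{LM}. We include the short proof.

\begin{lemma}\label{lem:fold}
If $V\in E$, then $V^\pm\in E$ and
\[
\|V^+\|_*^2+\|V^-\|_*^2\leq2\|V\|_*^2 .
\]
Equality holds only if $V$ is even in $x_3$.
\end{lemma}

\begin{proof}
The number $\|V\|_*^2$ is the least Dirichlet energy of an extension of $V$ to $\R^3\times(0,\infty)$. It is attained only by the harmonic extension $u$. The functions $u^\pm(x,t)=u(x',\pm|x_3|,t)$ extend $V^\pm$, and their energies add up to $2\|V\|_*^2$. This proves the inequality. In case of equality $u^+$ is harmonic. It agrees with $u$ on an open set, hence everywhere.
\end{proof}

\subsection{Regularized Fredholm determinants}
Let $\Sch^p$ denote the Schatten classes. For an integer $p\geq 2$ and $Y\in\Sch^p$ with eigenvalues $y_j$, set
\[
{\det}_p(1+Y)=\prod_j(1+y_j)\exp\sum_{k=1}^{p-1}\frac{(-y_j)^k}{k}.
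\]
This function is Lipschitz on bounded subsets of $\Sch^p$, and $|{\det}_p(1+Y)|\leq\exp(C\|Y\|_{\Sch^p}^p)$ \cite[Chapter 9]{Si}.

Write $J=\sgn D$ and $X_V=P_VQ_V$, where
\[
P_V=J|D|^{-1/2}|V|^{1/2},\qquad Q_V=(\sgn V)|V|^{1/2}|D|^{-1/2}.
\]
By Cwikel's estimate \cite[Theorem 4.2]{Si}, the $j$-th singular values of $P_V$ and $Q_V$ are at most $Cj^{-1/6}\|V\|_3^{1/2}$. So these operators lie in $\Sch^8$, and the linear map $V\mapsto X_V$ satisfies
\[
\|X_V\|_{\Sch^4}\leq C\|V\|_3 .
\]
Since $X_V^*=JX_VJ$, the number ${\det}_4(1-iX_V)$ is the complex conjugate of ${\det}_4(1+iX_V)$. Therefore
\begin{equation}\label{eq:Z4}
\cZ(V)=e^{-\frac18\|V\|_*^2}\,{\det}_2(1+X_V^2)=e^{-\frac18\|V\|_*^2}\,\big|{\det}_4(1+iX_V)\big|^2 .
\end{equation}
It follows that $\cZ$ is even, is Lipschitz on bounded subsets of $E$, and satisfies
\begin{equation}\label{eq:crude}
0\leq\cZ(V)\leq\exp\big(C\|V\|_3^4-\tfrac18\|V\|_*^2\big).
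\end{equation}

\subsection{Conformal invariance}

\begin{lemma}\label{lem:invariance}
For every M\"obius transformation $f$ and every $V\in E$, one has $\cZ(V_f)=\cZ(V)$.
\end{lemma}

\begin{proof}
The operator $X_V$ has the same non-zero eigenvalues, with multiplicities, as
\[
A_V:=Q_VP_V=(\sgn V)|V|^{1/2}G|V|^{1/2}.
\]
Translations and dilations change $A_V$ by a unitary conjugation. For the inversion $\iota(x)=x/|x|^2$, put $\hat x=\sigma\cdot x/|x|$. The Clifford relations give
\[
G(\iota x-\iota y)=-|x|^2|y|^2\,\hat x\,G(x-y)\,\hat y .
\]
Hence the unitary map $\psi\mapsto|x|^{-3}\hat x\,(\psi\circ\iota)$ conjugates $A_V$ to $-A_{V_\iota}$. The product in \eqref{eq:Z} depends only on the squares $\mu_j^2$, and the maps just considered generate the M\"obius group.
\end{proof}

\subsection{Comparison with the zeta determinant}

\begin{proposition}\label{prop:zeta}
Let $g=V^2|dx|^2$ be a smooth conformal metric on $\sph^3$. Then
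\[
\det(D_g^2+m^2)=\cZ(mV)\det(D_{g_0}^2).
\]
\end{proposition}

\begin{proof}
First, $\det D_g^2=\det D_{g_0}^2$, by the argument of \cite{PR}. Indeed, along $g_t=e^{2t\omega}g_0$ one has $\partial_t\zeta_{g_t}(s)=2s\Tr(\omega|D_{g_t}|^{-2s})$. The last trace vanishes at $s=0$, because the heat expansion has no constant term in odd dimensions.

Let $\lambda_j$ be the eigenvalues of $D_g$, let $x_j=m^2/\lambda_j^2$, and let $\zeta_{g,m}$ be the zeta function of $D_g^2+m^2$. Then
\[
\zeta_{g,m}(s)-\zeta_g(s)+sm^2\zeta_g(s+1)=\sum_j|\lambda_j|^{-2s}\big((1+x_j)^{-s}-1+sx_j\big).
\]
The series converges for $\operatorname{Re}s>-\frac12$, and $\zeta_g$ is regular at $1$. Differentiating at $s=0$ gives
\[
\frac{\det(D_g^2+m^2)}{\det D_g^2}=e^{m^2\zeta_g(1)}\prod_j(1+x_j)e^{-x_j}.
\]
The numbers $m/\lambda_j$ are the eigenvalues of $A_{mV}$. So it remains to prove that
\begin{equation}\label{eq:zeta1}
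\zeta_g(1)=-\tfrac18\|V\|_*^2 .
\end{equation}

Let $k_t(x,y)$ and $h(x,y)=\int_0^\infty k_t(x,y)\,dt$ be the matrix traces of the kernels of $e^{-tD_g^2}$ and $D_g^{-2}$, in the trivialization used in \eqref{eq:green}. Fix $x$, let $y$ be close to $x$, and put $d=\operatorname{dist}_g(x,y)$. The heat expansion \cite[Chapter 2]{BGV} gives
\[
k_t(x,y)=(4\pi t)^{-3/2}e^{-d^2/4t}\,\tau(x,y)+O(t^{-1/2}),\qquad 0<t\leq1,
\]
uniformly in $y$, where $\tau$ is the trace of the parallel transport. This transport lies in $SU(2)$, so $\tau=2+O(d^2)$. For large $t$ the kernel $k_t$ decays exponentially. Dominated convergence then yields
\[
\rho(x):=\lim_{y\to x}\Big(h(x,y)-\frac1{2\pi d}\Big)=\int_0^\infty\big(k_t(x,x)-2(4\pi t)^{-3/2}\big)\,dt .
\]
By the Mellin representation of $\zeta_g$ in the strip $\frac12<\operatorname{Re}s<\frac32$, it follows that $\zeta_g(1)=\int\rho\,dv_g$.

To compute $\rho$, put $\Gamma_x(z)=(4\pi|x-z|)^{-1}$. As distributions in $z$,
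\[
\tr\big(G(x-z)G(z-y)\big)=2\nabla\Gamma_x\cdot\nabla\Gamma_y=\Delta(\Gamma_x\Gamma_y)+\frac{\delta_x+\delta_y}{4\pi|x-y|}.
\]
Together with \eqref{eq:green} this gives
\[
V(x)V(y)\,h(x,y)=\frac{V(x)+V(y)}{4\pi|x-y|}+\int_{\R^3}\Gamma_x\Gamma_y\,\Delta V\,dz .
\]
Since $d=\frac12(V(x)+V(y))|x-y|\,(1+O(d^2))$, the first term on the right contributes $\frac1{2\pi d}+O(d)$ to $h$. The operator $(-\Delta)^{-1/2}$ has kernel $(2\pi^2|x-z|^2)^{-1}$, so the second term tends to $-\frac18\sqrt{-\Delta}\,V(x)$. Thus $\rho=-\frac18V^{-2}\sqrt{-\Delta}\,V$. Integration against $V^3dx$ gives \eqref{eq:zeta1}.
\end{proof}

\subsection{The round sphere}
Define $\varphi:[0,\infty)\to[0,\infty)$ by $\varphi(2\pi^2m^3)=\Phi(m)$.

\begin{lemma}\label{lem:round}
One has $\cZ(\pm mV_0)=e^{-\Phi(m)}$. The derivative $\varphi'$ is decreasing and tends to $\frac1{3\pi}$ at infinity. In particular,
\begin{equation}\label{eq:subadd}
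\varphi(v+w)\leq\varphi(v)+\varphi(w),\qquad v,w\geq0 .
\end{equation}
\end{lemma}

\begin{proof}
From $\sqrt{-\Delta}\,V_0=V_0^2$ we get $\|V_0\|_*^2=2\pi^2$. With sums taken over $\lambda=\frac12,\frac32,\dots$, we therefore have
\[
-\log\cZ(mV_0)=\frac{\pi^2m^2}4+2\sum_\lambda\Big(\lambda^2-\frac14\Big)\Big(\frac{m^2}{\lambda^2}-\log\Big(1+\frac{m^2}{\lambda^2}\Big)\Big).
\]
The derivative with respect to $m$ is
\[
\frac{\pi^2m}2+4m\sum_\lambda\Big(\frac{m^2+\frac14}{\lambda^2+m^2}-\frac1{4\lambda^2}\Big)=2\pi\Big(m^2+\frac14\Big)\tanh(\pi m),
\]
because $\sum_\lambda(\lambda^2+m^2)^{-1}=\frac{\pi}{2m}\tanh(\pi m)$. This proves the first claim.

Next,
\[
\varphi'(2\pi^2m^3)=\frac1{3\pi}\Big(1+\frac1{4m^2}\Big)\tanh(\pi m).
\]
The logarithmic derivative of the right-hand side is $\frac{2\pi}{\sinh2\pi m}-\frac2{m(1+4m^2)}$. It is negative, since $\sinh2\pi m>2\pi m+\frac43\pi^3m^3>\pi m(1+4m^2)$. So $\varphi$ is concave with $\varphi(0)=0$, which gives \eqref{eq:subadd}.
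\end{proof}

\section{The sharp inequality}\label{sec:inequality}

In this section and the next we take Theorem \ref{thm:reflection} for granted. That theorem says nothing about the case of equality. We obtain strictness from Lemma \ref{lem:fold} instead, by working with
\[
\cZ_\varepsilon(V)=e^{-\varepsilon\|V\|_*^2}\cZ(V),\qquad\varepsilon>0 .
\]

\begin{proposition}\label{prop:symmetry}
Let $\varepsilon,m>0$. Suppose that $V$ maximizes $\cZ_\varepsilon$ among the elements of $E$ with $\|V\|_3^3=2\pi^2m^3$. Then $V$ is a M\"obius image of $mV_0$ or of $-mV_0$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:round} the maximum is positive. Let $S$ be a sphere or a plane that bisects the measure $|V|^3dx$. We claim that $V$ is invariant under the inversion in $S$.

By Lemma \ref{lem:invariance} we may assume that $S=\{x_3=0\}$. Then $V^+$ and $V^-$ have the same $L^3$ norm as $V$. Maximality and Theorem \ref{thm:reflection} give
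\[
\cZ_\varepsilon(V)^2\geq\cZ_\varepsilon(V^+)\cZ_\varepsilon(V^-)\geq\cZ_\varepsilon(V)^2\,e^{\varepsilon(2\|V\|_*^2-\|V^+\|_*^2-\|V^-\|_*^2)} .
\]
So equality holds in Lemma \ref{lem:fold}, and the claim follows.

Now regard $U=V/V_0$ as a function on $\sph^3\subset\R^4$. The measure $|U|^3dv_{g_0}$ has no atoms. It therefore has a conformal barycenter in the open unit ball, and this point depends equivariantly on the measure \cite{DE}. After a M\"obius transformation the barycenter is the origin.

Given $e\in\sph^3$, some sphere $\{y\cdot e=t\}$ with $|t|<1$ bisects the measure. By the claim, the inversion in this sphere preserves the measure, so its extension to the ball fixes the origin. This forces $t=0$. Thus $U$ is invariant under every orthogonal reflection, and hence is constant.
\end{proof}

The loss of compactness is controlled by the following lemma.

\begin{lemma}\label{lem:split}
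If $V\in E$ and $r_n\rightharpoonup0$ in $E$, then
\[
\cZ_\varepsilon(V+r_n)=\cZ_\varepsilon(V)\cZ_\varepsilon(r_n)+o(1).
\]
\end{lemma}

\begin{proof}
Let $\psi\in L^2$ and $u=|D|^{-1/2}\psi\in L^3$. The sequence $(r_n)$ is bounded in $L^3$ and tends to zero in $L^{3/2}_{\rm loc}$. Approximating $u$ by bounded functions with compact support, we obtain
\[
\|X_{r_n}\psi\|_2\leq C\|r_nu\|_{3/2}\to0 .
\]
So $X_{r_n}$ and $X_{r_n}^*=JX_{r_n}J$ tend to zero strongly. They are also bounded in $\Sch^4$.

Given $\delta>0$, choose an orthogonal projection $\Pi$ of finite rank with $\|X_V-\Pi X_V\Pi\|_{\Sch^4}<\delta$. By the strong convergence, $X_{r_n}-\Pi^\perp X_{r_n}\Pi^\perp\to0$ in $\Sch^4$. The function ${\det}_4$ is multiplicative on direct sums and Lipschitz on bounded sets. Hence
\[
\limsup_{n\to\infty}\big|{\det}_4(1+iX_V+iX_{r_n})-{\det}_4(1+iX_V)\,{\det}_4(1+iX_{r_n})\big|\leq C\delta,
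\]
with $C$ independent of $\delta$. Since $\|V+r_n\|_*^2=\|V\|_*^2+\|r_n\|_*^2+o(1)$, the lemma follows from \eqref{eq:Z4}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:flat}]
Equality for $\pm mV_0$ is part of Lemma \ref{lem:round}. Suppose that \eqref{eq:flat} fails for some element of $E$. Then there are $v_0,\varepsilon>0$ such that
\[
M:=\sup\Big\{\cZ_\varepsilon(V)\,e^{\varphi(\|V\|_3^3)}:\ V\in E,\ \|V\|_3^3\leq v_0\Big\}>1 .
\]
Let $(V_n)$ be a maximizing sequence. By \eqref{eq:crude}, the number $M$ is finite, $(V_n)$ is bounded in $E$, and $\liminf\|V_n\|_3>0$.

Using (C1) and Lemma \ref{lem:invariance}, we may assume that $V_n=V+r_n$, where $V\neq0$ and $r_n\to0$ weakly in $E$ and almost everywhere. Put $v=\|V\|_3^3$. Along a subsequence, $\|r_n\|_3^3\to w$ and $\cZ_\varepsilon(r_n)\to\kappa$. By (C2) and Lemma \ref{lem:split},
\begin{equation}\label{eq:M}
v+w\leq v_0,\qquad M=\cZ_\varepsilon(V)\,\kappa\,e^{\varphi(v+w)} .
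\end{equation}
In particular $\kappa>0$.

Let $W\in E$ satisfy $\|W\|_3^3=v$. By (C2) there are numbers $s_n\to1$ such that $s_n(W+r_n)$ is admissible in the definition of $M$. Lemma \ref{lem:split} and the Lipschitz property of $\cZ_\varepsilon$ give
\[
M\geq\cZ_\varepsilon(W)\,\kappa\,e^{\varphi(v+w)} .
\]
Comparing with \eqref{eq:M}, we see that $V$ maximizes $\cZ_\varepsilon$ at its own $L^3$ norm. By Proposition \ref{prop:symmetry} and Lemma \ref{lem:round},
\[
\cZ_\varepsilon(V)\,e^{\varphi(v)}=e^{-\varepsilon\|V\|_*^2}<1 .
\]

Finally $w<v_0$, so $r_n$ is admissible for large $n$, and $\kappa e^{\varphi(w)}\leq M$. Now \eqref{eq:subadd} and \eqref{eq:M} yield
\[
M\leq\cZ_\varepsilon(V)e^{\varphi(v)}\cdot\kappa e^{\varphi(w)}<M,
\]
a contradiction.
\end{proof}

\section{Classification of the extremal metrics}\label{sec:classification}

Inequality \eqref{eq:main} follows from Theorem \ref{thm:flat} and Proposition \ref{prop:zeta}. For the case of equality the perturbation by $\varepsilon$ is no longer available. We use instead that the double of an extremal metric is again extremal, and that an extremal cannot have a crease.

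\begin{lemma}\label{lem:crease}
Suppose that $g$ gives equality in \eqref{eq:main}. Then every round $2$-sphere that bisects the volume of $g$ is totally geodesic for $g$.
\end{lemma}

\begin{proof}
Choose a stereographic chart in which the sphere is the plane $\{x_3=0\}$, and write $m^2g=V^2|dx|^2$. Then $\cZ(V)=e^{-\Phi(m)}$. By Theorems \ref{thm:flat} and \ref{thm:reflection}, the function $W=V^+$ also gives equality in \eqref{eq:flat}. Note that $0<W\leq C(1+|x|^2)^{-1}$.

We first show that $\sqrt{-\Delta}\,W$ is bounded. Write $X=X_W$ and $A=A_W$. Since $A$ is self-adjoint, $1+X^2$ is invertible. The functional $\log\cZ+\varphi(\|\cdot\|_3^3)$ has a maximum at $W$. Differentiating in the direction of $\eta\in C_c^\infty(\R^3)$ gives
\begin{equation}\label{eq:EL}
\frac14\langle W,\eta\rangle_*+2\Tr\big(X^3(1+X^2)^{-1}X_\eta\big)=3\varphi'(2\pi^2m^3)\int W^2\eta\,dx .
\end{equation}
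We have $X^3(1+X^2)^{-1}=P_WA(1+A^2)^{-1}AQ_W$. Hence the trace in \eqref{eq:EL} equals
\[
\Tr\big((\sgn\eta)\,N(1+A^2)^{-1}N^*\big),\qquad N=|\eta|^{1/2}\,GWG\,W^{1/2}.
\]
The kernel of $GWG$ is bounded by
\[
C\int\frac{dz}{|x-z|^2|z-y|^2}=\frac{C'}{|x-y|}.
\]
So the absolute value of the trace is at most
\[
\|N\|_{\Sch^2}^2\leq C\iint\frac{|\eta(x)|\,W(y)}{|x-y|^2}\,dx\,dy\leq C\|\eta\|_1 .
\]
By \eqref{eq:EL} it follows that $\sqrt{-\Delta}\,W\in L^\infty(\R^3)$.

Now put $a(x')=\partial_3V(x',0)$. The function $W-a(x')|x_3|$ is locally of class $C^{1,1}$. Fix $x'$, and let $x=(x',s)$ with $0<s<1$. For $|z|<1$ we then have, uniformly in $s$,
\[
W(x+z)+W(x-z)-2W(x)=2a(x')\,(|z_3|-s)_++O(|z|^2).
\]
Formula \eqref{eq:half} gives
\[
\sqrt{-\Delta}\,W(x',s)=-\frac{a(x')}{\pi^2}\int_{|z|<1}\frac{(|z_3|-s)_+}{|z|^4}\,dz+O(1).
\]
The left-hand side is continuous off the plane and bounded, whereas the integral tends to $+\infty$ as $s\downarrow0$. Therefore $a\equiv0$, which means that the plane is totally geodesic for $V^2|dx|^2$. By continuity, the second fundamental form also vanishes at the pole of the projection.
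\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Only the case of equality remains. If $g=f^*g_0$, the two operators have the same spectrum, so equality holds.

Conversely, assume equality. Let $p\in\sph^3$ and let $\nu\in T_p\sph^3$ be non-zero. In a stereographic chart with pole $p$, the round spheres through $p$ that are orthogonal to $\nu$ become a family of parallel planes. One of them bisects the volume of $g$, and it is totally geodesic by Lemma \ref{lem:crease}. The Codazzi equation then gives $\Ric_g(\nu,\xi)=0$ for all $\xi\perp\nu$.

Since $p$ and $\nu$ are arbitrary, Schur's lemma shows that $g$ is Einstein. In dimension three this means that $g$ has constant curvature. As its volume is $2\pi^2$, there is an isometry $f:(\sph^3,g)\to(\sph^3,g_0)$. This map is conformal for $g_0$, because $g$ is conformal to $g_0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
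(i) Let $\vartheta(u)=\Tr e^{-uD_g^2}-\Tr e^{-uD_{g_0}^2}$. The volumes agree, so $\vartheta(u)=O(u^{-1/2})$ as $u\to0$. At infinity $\vartheta$ decays exponentially. Since the massless determinants agree, for every $t>0$ we have
\[
\int_0^\infty(1-e^{-tu})\,\vartheta(u)\,\frac{du}u=\log\frac{\det(D_g^2+t)}{\det(D_{g_0}^2+t)}\leq0 .
\]
Multiply by $t^{-s-1}$ and integrate over $t>0$. For $\frac12<s<1$ Fubini's theorem applies and gives
\[
\frac{\Gamma(1-s)\Gamma(s)}{s}\big(\zeta_g(s)-\zeta_{g_0}(s)\big)\leq0 .
\]
By Theorem \ref{thm:main} the inequality is strict unless $g=f^*g_0$.

(ii) By Lemma \ref{lem:round}, $\varphi(v)\geq v/(3\pi)$ and $\varphi(v)/v\to1/(3\pi)$ as $v\to\infty$. The bound follows from Theorem \ref{thm:flat}. Its optimality follows by taking $V=mV_0$ with $m\to\infty$.
\end{proof}

\section{On the determinant of a reflected potential}\label{sec:reflection}

It remains to prove Theorem \ref{thm:reflection}. Write $\theta(x',x_3)=(x',-x_3)$ and $W^\theta=W\circ\theta$. We first treat potentials that vanish near the plane $\{x_3=0\}$, and then argue by density.

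\subsection{Factorization for separated supports}
Let $\Omega$ be a ball whose closure lies in $\{x_3>0\}$. On $L^2(\Omega,\C^2)$, let $G_0$ be the compression of $G$. It is self-adjoint and belongs to $\Sch^4$. Let $B$ be the operator on the same space with kernel
\[
B(x,y)=\frac{\big(\sigma\cdot(x-\theta y)\big)\sigma_3}{4\pi|x-\theta y|^3}.
\]

\begin{lemma}\label{lem:B}
The operator $B$ is non-negative and of trace class.
\end{lemma}

\begin{proof}
For $z\in\R^2$ and $s>0$,
\[
\frac1{4\pi\sqrt{|z|^2+s^2}}=\int_{\R^2}\frac{e^{ip\cdot z-s|p|}}{2|p|}\,\frac{dp}{(2\pi)^2}.
\]
Differentiating in $z$ and in $s$, we find
\[
B(x,y)=\int_{\R^2}\frac12\Big(1-\frac{i(p_1\sigma_1+p_2\sigma_2)\sigma_3}{|p|}\Big)e^{ip\cdot(x'-y')}e^{-|p|(x_3+y_3)}\,\frac{dp}{(2\pi)^2}.
\]
The matrix factor in the integrand is an orthogonal projection, so $B\geq0$. A non-negative operator whose kernel is continuous on $\overline\Omega\times\overline\Omega$ is of trace class.
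\end{proof}

For a real $V\in C_c^\infty(\Omega)$ such that $1+iG_0V$ is invertible, define the trace class operator
\[
K_V=B^{1/2}\,V(1+iG_0V)^{-1}B^{1/2}.
\]
Its adjoint is $K_V^*=B^{1/2}V(1-iG_0V)^{-1}B^{1/2}$.

\begin{proposition}\label{prop:factor}
Let $V,W\in C_c^\infty(\Omega)$ be real, and suppose that $1+iG_0V$ and $1+iG_0W$ are invertible. Then
\begin{equation}\label{eq:factor}
\cZ(V+W^\theta)=\cZ(V)\,\cZ(W)\,\big|\det(1+K_VK_W^*)\big|^2,
\end{equation}
where the last determinant is the ordinary Fredholm determinant.
\end{proposition}

\begin{proof}
The non-zero eigenvalues of $X_{V+W^\theta}$ are those of $G(V+W^\theta)$ acting on $L^2(\Omega\cup\theta\Omega,\C^2)$. Identify $L^2(\theta\Omega,\C^2)$ with $L^2(\Omega,\C^2)$ through $\psi\mapsto\sigma_3\,\psi\circ\theta$. Since $\sigma_3G(\theta x)\sigma_3=-G(x)$, the compression of $G$ becomes
\[
\begin{pmatrix}G_0&iB\\-iB&-G_0\end{pmatrix}.
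\]
Thus $iG(V+W^\theta)$ becomes $Y=Y_0+N$, where
\[
Y_0=\begin{pmatrix}iG_0V&0\\0&-iG_0W\end{pmatrix}\in\Sch^4,\qquad
N=\begin{pmatrix}0&-BW\\BV&0\end{pmatrix}\in\Sch^1 .
\]
We use the identity
\begin{equation}\label{eq:perturb}
{\det}_4(1+Y)={\det}_4(1+Y_0)\,\det\big(1+(1+Y_0)^{-1}N\big)\,\exp\sum_{k=1}^3\frac{(-1)^k}{k}\Tr(Y^k-Y_0^k).
\end{equation}
It is immediate for operators of finite rank. It extends to our case by approximating $Y_0$ in $\Sch^4$ and $N$ in $\Sch^1$. We now evaluate the three factors.

The first has modulus $|{\det}_4(1+iX_V)|\,|{\det}_4(1+iX_W)|$.

By the Schur complement formula and cyclicity, the second equals
\[
\det\big(1+(1+iG_0V)^{-1}BW(1-iG_0W)^{-1}BV\big)=\det(1+K_VK_W^*).
\]

In the third, all terms containing an odd number of factors $N$ are off-diagonal and have trace zero. The term with $k=3$ is therefore
\[
-\Tr(Y_0N^2)=i\Tr(G_0\,VBWBV)-i\Tr(G_0\,WBVBW).
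\]
It is purely imaginary, since $G_0$, $VBWBV$ and $WBVBW$ are self-adjoint. By \eqref{eq:cross}, the term with $k=2$ is
\[
\frac12\Tr N^2=-\Tr(BVBW)=-\frac1{8\pi^2}\iint\frac{V(x)W(y)}{|x-\theta y|^4}\,dx\,dy=\frac18\langle V,W^\theta\rangle_* .
\]
So the squared modulus of the exponential in \eqref{eq:perturb} is $\exp(\frac14\langle V,W^\theta\rangle_*)$. This cancels the mixed term in $\exp(-\frac18\|V+W^\theta\|_*^2)$, and \eqref{eq:factor} follows from \eqref{eq:Z4}.
\end{proof}

\subsection{The general case: proof of Theorem \ref{thm:reflection}}
For trace class operators $K$ and $L$ one has
\[
\det(1+KL^*)=\sum_{k\geq0}\Tr\big(\Lambda^kK\,(\Lambda^kL)^*\big).
\]
The right-hand side is a Hilbert--Schmidt inner product on the exterior algebra. By the Cauchy--Schwarz inequality,
\[
|\det(1+KL^*)|^2\leq\det(1+KK^*)\det(1+LL^*).
\]
Applying \eqref{eq:factor} to the pairs $(V,W)$, $(V,V)$ and $(W,W)$, we obtain
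\begin{equation}\label{eq:separated}
\cZ(V+W^\theta)^2\leq\cZ(V+V^\theta)\,\cZ(W+W^\theta).
\end{equation}

The invertibility assumptions can be dropped. Indeed, $G_0$ is compact, so they hold for $sV$ and $sW$ whenever $s$ lies outside a discrete set, and we may let $s\to1$. Moreover, every compact subset of $\{x_3>0\}$ is contained in a ball $\Omega$ as above. Hence \eqref{eq:separated} proves the theorem for all potentials in
\[
E_0=C_c^\infty(\R^3\setminus\{x_3=0\}).
\]

The functional $\cZ$ is continuous on $E$, and the linear maps $V\mapsto V^\pm$ are bounded by Lemma \ref{lem:fold}. It therefore suffices to show that $E_0$ is dense in $E$. Restricting the logarithmic cut-off functions of the plane to a line, we obtain $\eta_k\in C_c^\infty(\R)$, equal to $1$ near $0$, with $\eta_k\to0$ in $H^{1/2}(\R)$. For $\chi\in C_c^\infty(\R^2)$ the products $\chi(x')\eta_k(x_3)$ then tend to zero in $H^{1/2}(\R^3)$. Multiplication by a fixed $V\in C_c^\infty(\R^3)$ is bounded on this space, so the functions $(1-\eta_k(x_3))V\in E_0$ converge to $V$ in $E$. Since $C_c^\infty(\R^3)$ is dense in $E$, the proof is complete. \qed

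\end{document}
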